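\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ou}{\overline{u}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

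\begin{document}

\title[The sharp growth condition for 2D Euler]{Non-decaying Solutions to the 2D Euler Equations:\\ the Sharp Growth Condition at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the velocity may grow at spatial infinity in Yudovich's theorem. Suppose that the initial vorticity is bounded and that $|u_0(x)|\le Ch(|x|)$, with $h$ sublinear. If $\int_1^\infty h(r)r^{-2}\,dr$ is finite, there is a global solution with the same growth, and it is the only sublinear solution up to a change of frame. This covers every power $|x|^\alpha$ with $\alpha<1$; the previous range was $\alpha<1/2$. If the integral diverges, uniqueness fails among sublinear solutions, even for smooth data whose vorticity tends to zero at infinity. We also solve the equations globally for every bounded initial vorticity, with no condition at infinity, and classify all solutions of subquadratic growth. Finally, we show that bounded solutions of the 2D Euler and Navier--Stokes equations need not remain bounded uniformly in time.
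\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\noindent In \cite{AACK26}, Ambrose, Aschoff, Cozzi, and Kelliher construct global weak solutions of the surface quasi-geostrophic equations from bounded data having no decay. They control the low frequencies of the velocity by a Serfati identity, and they observe that uniqueness fails because one may pass to an accelerating frame. Both features originate in the theory of non-decaying solutions to the 2D Euler equations,
\begin{equation}\label{e:Euler}\tag{$E$}
\begin{cases}
\partial_t\omega+\dv(u\omega)=0&\text{in }[0,T]\times\R^2,\\
\dv u=0,\quad \curl u=\omega&\text{in }[0,T]\times\R^2,\\
u|_{t=0}=u_0&\text{in }\R^2.
\end{cases}
\end{equation}
If $u$ solves \eqref{e:Euler} and $U_\infty\colon[0,T]\to\R^2$ is continuous with $U_\infty(0)=0$, then
\begin{equation}\label{e:Frame}
\ou(t,x)=u\Big(t,\,x+\int_0^tU_\infty(s)\,ds\Big)-U_\infty(t)
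\end{equation}
is a solution with the same initial data. We call \eqref{e:Frame} a \textbf{change of frame}.

Two questions have guided this theory since the work of Serfati \cite{Serfati}. For which behavior of $u_0$ at infinity can the equations be solved? And is the choice of frame the only source of non-uniqueness? Linear growth is too much for the second question, since $u=a(t)(x_1,-x_2)$ is a solution for every continuous $a$. The natural class is therefore that of sublinear solutions. Well-posedness for general data has so far been confined to growth below $|x|^{1/2}$, the rate at which the usual formula for the pressure gradient diverges \cite{CK19,CobbKoch}.

Our main result locates the true threshold. By a \textbf{growth profile} we mean a continuous nondecreasing function $h\colon[0,\infty)\to[1,\infty)$ for which $h(r)/r$ is nonincreasing and tends to zero as $r\to\infty$. The threshold is the Dini condition
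\begin{equation}\label{e:Dini}
\int_1^\infty\frac{h(r)}{r^2}\,dr<\infty .
\end{equation}

\begin{theorem}\label{T:Main}
Let $h$ be a growth profile.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Assume \eqref{e:Dini}. Let $u_0$ be divergence-free, with $\curl u_0\in L^\infty(\R^2)$ and $|u_0(x)|\le Ch(|x|)$. Then \eqref{e:Euler} has a solution $u$ on $[0,\infty)$ such that, for every $T>0$,
\[
|u(t,x)|\le C_T\,h(|x|)\quad\text{on }[0,T]\times\R^2 .
\]
Every sublinear solution on $[0,T]$ with initial velocity $u_0$ is obtained from $u$ by a change of frame.
\item Assume that \eqref{e:Dini} fails. Then there is a smooth divergence-free $u_0$ with $|u_0(x)|\le h(|x|)$, whose vorticity tends to zero at infinity together with all of its derivatives, for which \eqref{e:Euler} has uncountably many sublinear solutions on $[0,1]$. They are smooth in $x$, and no two of them are related by a change of frame.
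\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) applies to growth $|x|^\alpha$ for all $\alpha<1$, and to $|x|/\log^{p}|x|$ for $p>1$. Part (ii) applies to $|x|/\log|x|$. In (ii) the solutions are $o(|x|)$; we do not claim that they are $O(h)$. Nor do we decide whether every datum has a sublinear solution when \eqref{e:Dini} fails.
\end{remark}

We use the following notion of solution.

\begin{definition}\label{D:Solution}
A solution to \eqref{e:Euler} on $[0,T]$ is a continuous vector field $u$ on $[0,T]\times\R^2$, with $\omega=\curl u\in L^\infty([0,T]\times\R^2)$ and $u(0)=u_0$, that satisfies the first two lines of \eqref{e:Euler} in the sense of distributions. It is \textbf{sublinear} if $\sup_t|u(t,x)|=o(|x|)$ as $|x|\to\infty$, and \textbf{subquadratic} if $\sup_t|u(t,x)|=o(|x|^2)$.
\end{definition}

A general bounded vorticity has no sublinear velocity at all. Our second theorem shows that the equations can be solved regardless. Fix a radial function $\varphi\in C_c^\infty(B_1)$ with $\varphi\ge0$ and $\int\varphi=1$, and let $\varphi_R=R^{-2}\varphi(\cdot/R)$. For divergence-free $u$, set
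\[
U_R[u]=\int\varphi_R\,u,\qquad A_R[u]=\frac12\int\varphi_R\,(\nabla u+\nabla u^T),\qquad \Pi_Ru=U_R[u]+A_R[u]x .
\]
Then $\Pi_R$ is a projection onto the four-dimensional space
\[
\cA=\{x\mapsto U+Ax:\ U\in\R^2,\ A\text{ symmetric and traceless}\}.
\]
We write $\Pi=\Pi_1$ and call $\Pi u(t)$ the \textbf{gauge} of $u$. It records the mean velocity and the mean strain near the origin.

\begin{theorem}\label{T:Gauge}
For every $\omega_0\in L^\infty(\R^2)$ and every continuous $L\colon[0,T]\to\cA$ there is exactly one subquadratic solution with initial vorticity $\omega_0$ and gauge $\Pi u(t)=L(t)$. It satisfies
\[
|u(t,x)|\le C\,(1+|x|)\log(2+|x|),
\]
its vorticity is transported by its measure-preserving flow, and it is smooth in $x$ if $\omega_0$ is smooth. If $\omega_0^n\to\omega_0$ weak-$*$ in $L^\infty$ and $L^n\to L$ uniformly, then the corresponding velocities converge locally uniformly.
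\end{theorem}

The growth restriction in Theorem \ref{T:Gauge} is optimal: $u=t\nabla(x_1^3-3x_1x_2^2)$ is a solution with zero vorticity, zero gauge, and zero initial velocity.

Our last result concerns growth in time. For bounded data, the known bounds on $\|u(t)\|_{L^\infty}$ grow linearly in $t$, with or without viscosity, and it has been asked whether any growth actually occurs \cite{Zelik,GS,Gallay}.

\begin{theorem}\label{T:Time}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a smooth solution of \eqref{e:Euler}, with $u_0$ and all of its derivatives bounded, such that $\|u(t)\|_{L^\infty}\le C\log(2+t)$ and
\[
\limsup_{t\to\infty}\ \frac{1}{\log t}\,\sup_{x,y}|u(t,x)-u(t,y)|>0 .
\]
\item There is a divergence-free $u_0\in W^{1,\infty}(\R^2)$ for which the bounded mild solution of the 2D Navier--Stokes equations with unit viscosity satisfies $\limsup_{t\to\infty}\|u(t)\|_{L^\infty}=\infty$.
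\end{enumerate}
\end{theorem}

\smallskip\noindent\textbf{Our approach.}
The proof of Theorem \ref{T:Main} has three phases.

\smallskip\noindent\textbf{Phase I.}
We write the velocity equation modulo $\cA$, which removes all divergences from the pressure. An energy estimate with a weight whose decay rate increases in time then gives Theorem \ref{T:Gauge}. The problem becomes that of deciding which gauges produce sublinear solutions.

\smallskip\noindent\textbf{Phase II.}
When \eqref{e:Dini} fails, we construct a datum for which every small diagonal strain does. The vorticity consists of weak shells of amplitude $\eps_j$ at the radii $4^j$. A shell deformed by a strain creates a strain of its own. If $s_j(t)$ is the strain just outside the $j$-th shell, then, to leading order,
\[
s_j(t)=s_{j-1}(t)-\eps_j\int_0^ts_j(\tau)\,d\tau .
\]
If $\sum\eps_j=\infty$, this forces $s_j\to0$ whatever the strain $s_0$ at the origin is. The shells screen the origin from infinity.

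\smallskip\noindent\textbf{Phase III.}
When \eqref{e:Dini} holds, we show that exactly one strain does. For existence we use a Serfati identity normalized at a large radius $\rho$. The one term that could cause blow-up then has the coefficient $\int_\rho^\infty h(r)r^{-2}\,dr$, which is as small as we please. For uniqueness we measure, scale by scale, the distance from the velocity to $\cA$. This distance obeys a closed linear inequality, because the self-interaction of a field in $\cA$ is a gradient.

\smallskip\noindent\textbf{A brief history of non-decaying solutions.}
Yudovich \cite{Yudovich} proved global well-posedness for bounded, integrable vorticity. Serfati \cite{Serfati} replaced integrability by boundedness of the velocity; see also \cite{Taniuchi,AKLN}. Kelliher \cite{Kelliher} showed that, among bounded solutions, a change of frame is the only source of non-uniqueness.

Benedetto, Marchioro, and Pulvirenti \cite{BMP} allowed power growth of the velocity, at the price of an integrability condition on the vorticity. Without such a condition, Cozzi \cite{Cozzi} treated velocities growing like a small power of the logarithm. Cozzi and Kelliher \cite{CK19} obtained short-time well-posedness when $h^2$, rather than $h$, satisfies \eqref{e:Dini}, and global well-posedness for very slow growth. The closest result to Theorem \ref{T:Main}(i) is that of Cobb and Koch \cite{CobbKoch}, who proved global well-posedness for growth $|x|^\alpha$ with $\alpha<1/2$. Elgindi and Jeong \cite{EJ} allowed arbitrary bounded vorticity within the class of $m$-fold symmetric solutions, $m\ge3$. Theorem \ref{T:Gauge} removes the symmetry. The datum in Theorem \ref{T:Main}(ii) is $4$-fold symmetric, so their uniqueness theorem does not extend to sublinear solutions that may break the symmetry.

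Non-uniqueness for the unforced equations has recently been proved for unbounded vorticity in $L^p$ \cite{Choi,Coiculescu,HQSZ}. The mechanism in Theorem \ref{T:Main}(ii) is different, since the solutions are smooth and the freedom comes from infinity.

Several of our tools are adapted from earlier work. We treat the stretching term by Yudovich's argument. Weighted and uniformly local energy estimates were used for non-decaying flows in \cite{Zelik,Gallay,CobbKoch}. Cutting off the Serfati identity in frequency follows \cite{Taniuchi,AACK26}, and optimizing the cutoff radius follows \cite{Serfati,CK19}. The description of the strain at a point as a sum over scales is central in \cite{KS,EJ}. The example behind Theorem \ref{T:Time} iterates the idea, used in \cite{CF,EPT}, of placing compactly supported vortices where the ambient flow is rigid.

\smallskip\noindent\textbf{Organization of the paper.}
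Section \ref{S:Prelim} collects estimates on the Biot--Savart law and the pressure. Phases I and II are carried out in Sections \ref{S:Gauge} and \ref{S:NonUnique}. Phase III occupies Sections \ref{S:Serfati} and \ref{S:Unique}, at the end of which we prove Theorem \ref{T:Main}. Section \ref{S:Time}, which is independent of the others, proves Theorem \ref{T:Time}.

\section{Definitions and preliminary lemmas}\label{S:Prelim}

We set
\[
K(x)=\frac{x^\perp}{2\pi|x|^2},\qquad \jx=(1+|x|^2)^{1/2},\qquad \ell(x)=1+\log\jx,\qquad \mu(E)=E\log\Big(e+\frac1E\Big),
\]
where $x^\perp=(-x_2,x_1)$. The function $\mu$, with $\mu(0)=0$, is increasing and satisfies $E\le\mu(E)$ and $\int_0^1dE/\mu(E)=\infty$. We let $D_0=B_1$ and $D_j=B_{2^j}\setminus B_{2^{j-1}}$ for $j\ge1$. For a weight $W$ we write $\|f\|_W^2=\int W|f|^2$. We fix a norm $|\cdot|$ on $\cA$. Our convention for matrix fields is $\dv(u\otimes v)=u\cdot\nabla v$ when $\dv u=0$.

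A divergence-free and curl-free field has harmonic components. Hence, by Liouville's theorem, such a field lies in $\cA$ if it is $o(|x|^2)$.

\subsection{The Biot--Savart law for bounded vorticity}

\begin{lemma}\label{L:BS}
Let $\|\omega\|_{L^\infty}\le M$. There is a unique divergence-free field $\cK\omega=o(|x|^2)$ with curl $\omega$ and $\Pi\cK\omega=0$. Every divergence-free field $u=o(|x|^2)$ with curl $\omega$ equals $\Pi u+\cK\omega$, is locally log-Lipschitz, and satisfies, for all $R\ge1$,
\begin{gather}
\|u-\Pi_Ru\|_{L^\infty(B_{2R})}\le CMR,\qquad
\int_{B_{2R}}\exp\Big(\frac{|\nabla(u-\Pi_Ru)|}{CM}\Big)\le CR^2,\label{e:BS1}\\
|A_R[u]|\le C(M+|\Pi u|)(1+\log R),\qquad |u(x)|\le C(M+|\Pi u|)\jx\ell(x).\label{e:BS2}
\end{gather}
The local log-Lipschitz bounds depend only on $M$ and $|\Pi u|$. If $\omega_n\to\omega$ weak-$*$ in $L^\infty$, then $\cK\omega_n\to\cK\omega$ locally uniformly.
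\end{lemma}

\begin{proof}
Define
\[
v_R(x)=\int\Big[K(x-y)-\one_{|y|>4R}\big(K(-y)+\nabla K(-y)x\big)\Big]\omega(y)\,dy .
\]
The subtracted terms lie in $\cA$, and the bracket is $O(|x|^2|y|^{-3})$ when $|y|>\max(4R,2|x|)$. So $v_R$ is divergence-free, has curl $\omega$, and is $O(|x|\log|x|)$ at infinity. We take $\cK\omega=v_1-\Pi v_1$. By Liouville's theorem, $u-v_R\in\cA$. This gives uniqueness, and also $u-\Pi_Ru=v_R-\Pi_Rv_R$.

On $B_{2R}$, the field $v_R$ is the sum of $K*(\one_{B_{4R}}\omega)$ and a smooth field bounded by $CMR$, with gradient bounded by $CM$. The classical estimates for the Biot--Savart law (see \cite[Chapter 8]{MB}) now give \eqref{e:BS1} and the log-Lipschitz bounds. Applying $A_{2R}$ and $U_{2R}$ to $u-\Pi_Ru$, we find
\[
|A_{2R}[u]-A_R[u]|\le CM,\qquad |U_{2R}[u]-U_R[u]|\le CMR .
\]
Summing over dyadic scales gives \eqref{e:BS2}. The last statement follows from the Arzel\`a--Ascoli theorem, \eqref{e:BS2}, and uniqueness.
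\end{proof}

For $u$ as in Lemma \ref{L:BS}, let $g[u]$ be the function equal to $|\nabla(u-\Pi_{2^j}u)|$ on $D_j$. Then
\begin{equation}\label{e:GradSplit}
|\nabla u|\le C|A_{2^j}[u]|+g[u]\quad\text{on }D_j .
\end{equation}

\begin{lemma}\label{L:Yudovich}
Let $u$ be as in Lemma \ref{L:BS}. If $0\le W\le\jx^{-9/2}$ and $|v|\le B\jx\ell$, then
\[
\int Wg[u]\,|v|^2\le C(M,B)\,\mu\big(\|v\|_W^2\big).
\]
\end{lemma}

\begin{proof}
By \eqref{e:BS1}, there is $c=c(M)>0$ such that $\int_{D_j}(g[u]-N)_+\le Ce^{-cN}|D_j|$ for all $N\ge0$. Also,
\[
\sum_j|D_j|\sup_{D_j}W|v|^2\le CB^2\sum_j2^{-j/2}(1+j)^2<\infty .
\]
So the integral is at most $NE+Ce^{-cN}$, where $E=\|v\|_W^2$. Take $cN=\log(e+1/E)$.
\end{proof}

\subsection{The pressure}
Let $N_{ij}$ be the distributional kernel of $\partial_i\partial_j(-\Delta)^{-1}$. For $|y|>1$, let $T_{ij}(x,y)$ be the Taylor polynomial of degree two of $x\mapsto N_{ij}(x-y)$ at $x=0$. It is harmonic in $x$. For a matrix field $F$, define
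\[
\cP F(x)=\int\big[N_{ij}(x-y)-\one_{|y|>1}T_{ij}(x,y)\big]F_{ij}(y)\,dy,\qquad \cN F=\dv F+\nabla\cP F .
\]
Then $-\Delta\cP F=\dv\dv F$, so $\cN F$ is divergence-free.

\begin{lemma}\label{L:Pressure}
If $W=\jx^{-\gamma}\ell^{-\sigma}$ with $13/2\le\gamma\le15/2$ and $\sigma\in\{0,1\}$, then
\begin{equation}\label{e:PBound}
\|\cP F\|_W\le C\|F\|_W .
\end{equation}
Moreover, for every vector field $\psi\in C_c^\infty(\R^2)$,
\begin{equation}\label{e:NTest}
\Big|\int\psi\cdot\cN F\Big|\le C_\psi\int|F|\jx^{-5}.
\end{equation}
\end{lemma}

\begin{proof}
Let $f_k$ be the root mean square of $F$ on $D_k$. We have $|T(x,y)|\le C(|y|^{-2}+|x|^2|y|^{-4})$. When $|y|>1$ and $|y|\ge2|x|$, the bracket defining $\cP$ is $O(|x|^3|y|^{-5})$. Since $\partial_i\partial_j(-\Delta)^{-1}$ is bounded on $L^2$, the root mean square of $\cP F$ on $D_j$ is at most
\[
C\sum_{k\le j+1}4^{j-k}f_k+C\sum_{k\ge j+2}8^{j-k}f_k .
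\]
Now $\|F\|_W$ is comparable to the $\ell^2$ norm of the sequence $2^{-(\gamma/2-1)k}(1+k)^{-\sigma/2}f_k$, and $9/4\le\gamma/2-1\le11/4$. Young's inequality for sequences gives \eqref{e:PBound}.

By the same kernel bounds, the adjoint of $\cP$ maps $\dv\psi$ to a bounded function that is $O(|y|^{-5})$. This gives \eqref{e:NTest}.
\end{proof}

\begin{lemma}\label{L:Velocity}
If $u$ is a subquadratic solution, then for all $t$,
\begin{equation}\label{e:Velocity}
u(t)-u_0+\int_0^t\cN(u\otimes u)\,ds\in\cA .
\end{equation}
Also, $\cN(L\otimes L)\in\cA$ for every $L\in\cA$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:BS}, $u\otimes u$ lies in $L^\infty(0,T;W^{1,2}_{loc})$ and is $O(\jx^2\ell^2)$. So $\cN(u\otimes u)\in L^\infty(0,T;L^2_{loc})$. The field in \eqref{e:Velocity} is divergence-free. It is curl-free because $\curl\dv(u\otimes u)=\dv(u\omega)$. Being harmonic, it is equal at $x$ to its average against $\varphi_R(x-\cdot)$ with $R=\jx$. After an integration by parts, \eqref{e:PBound} with $\gamma=7$ bounds this average by $CR^{3/2}$. Hence the field lies in $\cA$.

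The same argument applies to $\cN(L\otimes L)$, which is curl-free since $L\cdot\nabla L=\frac12\nabla|L|^2$.
\end{proof}

\subsection{A weighted energy inequality}

\begin{lemma}\label{L:Energy}
Let $u$ be a subquadratic solution. Let $w$ and $F$ belong to $L^\infty(0,T;W^{1,2}_{loc})$, with $\dv w=0$, $|w|\le C\jx\ell$, and $|F|\le C\jx^2\ell^2$. Suppose that
\[
\partial_tw=-(I-\Pi)\cN F,\qquad \dv F=u\cdot\nabla w+f .
\]
Let $W=\jx^{-\gamma(t)}$, where $\gamma$ is $C^1$ with values in $[9/2,11/2]$, and let $\sigma\in\{0,1\}$. Then
\[
\frac{d}{dt}\|w\|_W^2\le\int(\partial_tW+u\cdot\nabla W)|w|^2+2\int W|w||f|+C\|w\|_{W\ell^\sigma}\big\|\jx^{-1}F\big\|_{W\ell^{-\sigma}},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The field $w$ is Lipschitz in time with values in $L^2_{loc}$. We multiply its equation by $2Ww\,\chi(x/\rho)$, where $\chi$ is a cutoff function, integrate by parts, and let $\rho\to\infty$. The terms containing $\nabla\chi$ vanish in the limit, by the growth bounds and \eqref{e:PBound}. We obtain the first two terms in the statement, together with
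\[
2\int\cP F\;w\cdot\nabla W+2\int Ww\cdot\Pi\cN F .
\]
Since $|\nabla W|\le CW\jx^{-1}$, the first integral is controlled by \eqref{e:PBound} with the weight $W\jx^{-2}\ell^{-\sigma}$.

For the second, \eqref{e:NTest} and $\gamma\le11/2$ give $|\Pi\cN F|\le C\|\jx^{-1}F\|_{W\ell^{-\sigma}}$. Since $\gamma\ge9/2$, we also have $\int W|w|\jx\le C\|w\|_W$.
\end{proof}

\section{Solutions with arbitrary bounded vorticity}\label{S:Gauge}

\begin{prop}\label{P:GaugeUnique}
Two subquadratic solutions with the same initial vorticity and the same gauge are equal.
\end{prop}

\begin{proof}
Let $u$, $\ou$ be the solutions and let $v=u-\ou$. Then $\Pi v=0$ and $v(0)=0$. By Lemma \ref{L:Velocity}, we may apply Lemma \ref{L:Energy} with
\[
w=v,\qquad F=u\otimes v+v\otimes\ou,\qquad f=v\cdot\nabla\ou,\qquad\sigma=1 .
\]
Let $E=\|v\|_W^2$ and $E_1=\|v\|_{W\ell}^2$. By \eqref{e:BS2} and \eqref{e:GradSplit},
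\[
|u\cdot\nabla W|\le CW\ell,\qquad \jx^{-1}|F|\le C\ell|v|,\qquad |f|\le\big(C\ell+g[\ou]\big)|v| .
\]
Also, $\partial_tW=-\gamma'(t)(\ell-1)W$. With Lemma \ref{L:Yudovich}, we obtain
\[
E'\le-\gamma'(t)(E_1-E)+C_0E_1+C\mu(E).
\]
Here $C_0$ depends only on the bounds on the vorticities and on the gauge.

We choose $\gamma(t)=9/2+C_0t$. Then $E'\le C\mu(E)$ for $t\le1/C_0$, and Osgood's lemma gives $v=0$ on this interval. Finitely many repetitions cover $[0,T]$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:Gauge}}]
Set $\omega^n(t)=\omega_0$ for $t\le0$. On successive time intervals of length $1/n$, define
\[
u^n(t)=L(t)+\cK\omega^n(t-1/n),\qquad \omega^n(t)=\omega_0\circ(X^n_t)^{-1},
\]
where $X^n$ is the flow of $u^n$. By Lemma \ref{L:BS}, $u^n$ is continuous, divergence-free, locally log-Lipschitz, and bounded by $C\jx\ell$. Since $\int^\infty dr/(r\log r)=\infty$, the flow is globally defined. It consists of measure-preserving homeomorphisms. Thus $\|\omega^n(t)\|_{L^\infty}=\|\omega_0\|_{L^\infty}$, and all of these bounds are uniform in $n$.

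The transport equation shows that $t\mapsto\int\psi\,\omega^n(t)$ is Lipschitz, uniformly in $n$, for each test function $\psi$. Along a subsequence, therefore, $\omega^n(t)\to\omega(t)$ weak-$*$, uniformly in $t$. By Lemma \ref{L:BS}, $u^n\to u:=L+\cK\omega$ locally uniformly on $[0,T]\times\R^2$. So $u$ is a solution with gauge $L$. By Osgood's lemma, the flows and their inverses converge locally uniformly, and hence $\omega(t)=\omega_0\circ X_t^{-1}$.

Uniqueness is Proposition \ref{P:GaugeUnique}. Continuous dependence follows from uniqueness and the compactness argument just given.

Finally, suppose that $\omega_0$ is smooth. Trajectories that meet a compact set remain in a larger compact set, so $X_t^{-1}$ and $\omega(t)$ are locally H\"older continuous, uniformly in $t$. By interior Schauder estimates, so is $\nabla u$, and then so are $\nabla X_t^{-1}$ and $\nabla\omega$. Iterating gives smoothness.
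\end{proof}

\section{The non-uniqueness of sublinear solutions}\label{S:NonUnique}

\noindent In this section, $h$ is a growth profile for which \eqref{e:Dini} fails.

\subsection{The initial data}
Let $\delta>0$ be a small absolute constant, to be chosen. For $j\ge1$, set
\[
R_j=4^j,\qquad \eps_j=\delta\min\Big(\frac{h(R_j)}{R_j},\frac1j\Big),\qquad
\widetilde\eps_j=\sum_{i\le j}16^{i-j}\eps_i+\sum_{i>j}4^{j-i}\eps_i .
\]
The sequence $h(R_j)/R_j$ is nonincreasing and not summable. By Cauchy's condensation test, its minimum with $1/j$ is not summable either. We thus have
\begin{equation}\label{e:Eps}
\sum_j\eps_j=\infty,\qquad \sum_j\big(\eps_j^2+\widetilde\eps_j^{\,2}\big)\le C\delta^2,\qquad R_j\widetilde\eps_j\le2\delta h(R_j).
\end{equation}
The last inequality uses that $h$ is nondecreasing and $(\eps_j)$ is nonincreasing.

Fix $f\in C_c^\infty((1,2))$ with $\int f(r)\,dr/r=1$. Using polar coordinates $(r,\phi)$, define
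\[
\Omega=-f(r)\sin4\phi,\qquad \omega_0^j=\eps_j\,\Omega(\cdot/R_j),\qquad \omega_0=\sum_{j\ge1}\omega_0^j,\qquad u_0=\cK\omega_0 .
\]
The function $\omega_0$ is smooth and odd in each variable. It tends to zero at infinity with all of its derivatives.

Let $S=\operatorname{diag}(1,-1)$, and set
\[
G(y)=\frac{y_1y_2}{\pi|y|^4},\qquad \cR(m)=\int\Omega(y)\,G(e^{mS}y)\,dy .
\]
Suppose that $\omega$ is bounded, odd in each variable, and compactly supported outside $B_2$. Then $K*\omega$ vanishes at the origin, and its gradient there is $(\int G\omega)S$. By the mean value property,
\begin{equation}\label{e:ShellBS}
\cK\omega=K*\omega-\Big(\int G\omega\Big)Sx .
\end{equation}
In polar coordinates, $G=\sin2\phi/(2\pi r^2)$ and $Sy\cdot\nabla G=-\sin4\phi/(\pi r^2)$. Hence $\cR(0)=0$ and $\cR'(0)=1$. We fix $\kappa\in(0,1/4]$ such that
\begin{equation}\label{e:Kappa}
\cR'(m)-\kappa|\cR''(m)|\ge\tfrac12\quad\text{for }|m|\le\kappa .
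\end{equation}

\subsection{Screening of the strain}

\begin{prop}\label{P:Screening}
If $\delta$ is small enough, then $|u_0(x)|\le h(|x|)$ and the following holds. For every $a\in C^1([0,1])$ with $a(0)=0$ and $|a'|\le\delta$, the solution given by Theorem \ref{T:Gauge} with initial vorticity $\omega_0$ and gauge $a(t)Sx$ is sublinear on $[0,1]$.
\end{prop}

\begin{proof}
We first consider the solution $u$ with the same gauge and the initial vorticity $\sum_{j\le n}\omega_0^j$. All constants will be independent of $n$.

Let $X$ be the flow of $u$, and let $\omega^j(t)=\omega_0^j\circ X_t^{-1}$. The data and the gauge are invariant under the reflections in the two axes. By uniqueness, $X_t$ commutes with these reflections, so each $\omega^j$ is odd in each variable. Define, for as long as the supports stay away from the origin,
\[
\sigma_j=\int G\omega^j,\qquad s_0=a,\qquad s_j=s_{j-1}-\sigma_j,\qquad m_j(t)=\int_0^ts_j .
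\]
Since $\cR(0)=0$, we have $\sigma_j(0)=s_j(0)=0$. For $1\le|y|\le2$, define $Z_j$ by
\[
X_t(R_jy)=R_j\,e^{m_j(t)S}Z_j(t,y).
\]
Let $t_1\in(0,1]$ be maximal such that, for $t\le t_1$ and $1\le j\le n$,
\begin{equation}\label{e:Boot}
|s_j(t)|\le\kappa,\qquad |Z_j(t,y)-y|\le\tfrac14 .
\end{equation}
On $[0,t_1]$, the support of $\omega^j$ lies in the annulus $\Sigma_j=\{R_j/2\le|x|\le4R_j\}$.

\smallskip\noindent\emph{Step 1: the velocity near a shell.}
By \eqref{e:ShellBS},
\[
u-s_jSx=\sum_{i\le j}K*\omega^i+\sum_{j<i\le n}\big(K*\omega^i-\sigma_iSx\big).
\]
On $\Sigma_j$, a term of the first sum is bounded by $C\eps_iR_i^2/R_j$, and a term of the second by $C\eps_iR_j^2/R_i$. For $|i-j|\le2$, this follows from $\|K*\omega^i\|_{L^\infty}\le C\eps_iR_i$ and $|\sigma_i|\le C\eps_i$. Otherwise it follows from the decay of $K$ and from Taylor's formula at the origin, respectively. Therefore
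\begin{equation}\label{e:NearShell}
|u(t,x)-s_j(t)Sx|\le C\widetilde\eps_jR_j\quad\text{on }\Sigma_j .
\end{equation}
It follows that $|\partial_tZ_j|\le C\widetilde\eps_j$. For small $\delta$, this improves the second bound in \eqref{e:Boot}.

\smallskip\noindent\emph{Step 2: the recursion.}
The flow preserves measure and $G$ is homogeneous of degree $-2$, so
\[
\sigma_j=\eps_j\int\Omega(y)\,G\big(e^{m_jS}Z_j(t,y)\big)\,dy .
\]
Let $e_j=\sigma_j-\eps_j\cR(m_j)$. Then $e_j(0)=0$ and
\[
|e_j'|\le C\eps_j\sup_y\big(|\partial_tZ_j|+|s_j||Z_j-y|\big)\le C\eps_j\widetilde\eps_j .
\]
We have arrived at
\begin{equation}\label{e:Recursion}
s_j+\eps_j\cR(m_j)=s_{j-1}-e_j,\qquad \sum_j\|e_j\|_{C^1}\le C\sum_j\eps_j\widetilde\eps_j\le C\delta^2 .
\end{equation}

\smallskip\noindent\emph{Step 3: two energy estimates.}
In this step and the next, $(\cdot,\cdot)$ and $\|\cdot\|$ denote the inner product and norm of $L^2((0,t_1);e^{-t}dt)$. Let $\mathcal W(m)=\int_0^m\cR$, which is nonnegative for $|m|\le\kappa$. Integrating by parts,
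\[
(s_j,\cR(m_j))=e^{-t_1}\mathcal W(m_j(t_1))+\int_0^{t_1}e^{-t}\mathcal W(m_j)\,dt\ge0 .
\]
Taking the norm of both sides of \eqref{e:Recursion} gives
\begin{equation}\label{e:Energy0}
\|s_j\|\le\|s_{j-1}\|+C\eps_j\widetilde\eps_j .
\end{equation}
Next, differentiating \eqref{e:Recursion} gives $s_j'+\eps_j\cR'(m_j)s_j=s_{j-1}'-e_j'$. By \eqref{e:Kappa} and \eqref{e:Boot},
\begin{align*}
2\big(s_j',\cR'(m_j)s_j\big)
&=e^{-t_1}\cR'(m_j(t_1))s_j(t_1)^2+\int_0^{t_1}e^{-t}\big(\cR'(m_j)-\cR''(m_j)s_j\big)s_j^2\,dt\\
&\ge\tfrac12\|s_j\|^2 .
\end{align*}
Hence
\[
\|s_j'\|^2+\tfrac12\eps_j\|s_j\|^2\le\big(\|s_{j-1}'\|+\|e_j'\|\big)^2 .
\]
We first drop the second term on the left and iterate. We then retain it and sum over $j$. This yields
\begin{equation}\label{e:Energy1}
\|s_j'\|\le C\delta,\qquad \sum_j\eps_j\|s_j\|^2\le C\delta^2 .
\end{equation}
In particular, $|s_j|\le C\delta\le\kappa/2$ for small $\delta$. Both bounds in \eqref{e:Boot} have been improved, so $t_1=1$.

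\smallskip\noindent\emph{Step 4: infinitely many shells.}
Let $n\to\infty$. By Theorem \ref{T:Gauge}, the velocities converge locally uniformly to the solution in the statement, which we now call $u$. By \eqref{e:Energy1} and a diagonal argument, each $s_j$ converges uniformly along a common subsequence. The bounds \eqref{e:NearShell}, \eqref{e:Energy0}, and \eqref{e:Energy1} hold in the limit for all $j\ge1$.

Since $\sum\eps_j=\infty$, \eqref{e:Energy1} gives $\liminf\|s_j\|=0$. Since $\sum\eps_j\widetilde\eps_j<\infty$, \eqref{e:Energy0} then gives $\|s_j\|\to0$. Finally, $s_j(t)^2\le2e\|s_j\|\|s_j'\|$, so $s_j\to0$ uniformly on $[0,1]$. The annuli $\Sigma_j$ cover $\{|x|\ge2\}$ and $\widetilde\eps_j\to0$. Thus \eqref{e:NearShell} shows that $u$ is sublinear.

At $t=0$, \eqref{e:NearShell} and \eqref{e:Eps} give $|u_0(x)|\le C\delta h(|x|)$ for $|x|\ge2$. For $|x|\le2$, the same bound follows from \eqref{e:BS2}. We take $C\delta\le1$.
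\end{proof}

\begin{cor*}\end{cor*}
\begin{prop}\label{P:Inequivalent}
The solutions in Proposition \ref{P:Screening} all have the initial velocity $u_0$. Those corresponding to different functions $a$ are not related by a change of frame.
\end{prop}

\begin{proof}
The first claim holds because $a(0)=0$. By symmetry, each solution vanishes at $x=0$. Suppose that two of them, $u$ and $\ou$, satisfy \eqref{e:Frame}, and let $z(t)=\int_0^tU_\infty$. Setting $x=0$ gives $z'=u(t,z)$ with $z(0)=0$. Since $u$ is locally log-Lipschitz, $z\equiv0$. So $u=\ou$, and their gauges coincide.
\end{proof}

\section{A Serfati identity and a priori estimates}\label{S:Serfati}

\noindent From now on until the end of Section \ref{S:Unique}, $h$ satisfies \eqref{e:Dini} and $u_0$ is as in Theorem \ref{T:Main}(i).

We call a solution \textbf{normalized at scale $\rho$} if $U_\rho[u(t)]=U_\rho[u_0]$ for all $t$. Any sublinear solution can be normalized by a change of frame. Indeed, the equation
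\begin{equation}\label{e:Normalize}
z'(t)=(\varphi_\rho*u(t))(z(t))-U_\rho[u_0],\qquad z(0)=0,
\end{equation}
has a solution on $[0,T]$, and we may take $U_\infty=z'$ in \eqref{e:Frame}. A change of frame preserves sublinearity, and it preserves bounds of the form $|u|\le Ch(|x|)$.

Let $K_\lambda=\varphi_\lambda*K$. Since $\varphi$ is radial, $K_\lambda=K$ outside $B_\lambda$, and $\|K-K_\lambda\|_{L^1}\le C\lambda$. Let $\cG_\lambda$ be the array of second derivatives of $K_\lambda$ for which, formally, $K_\lambda*\curl\dv F=\cG_\lambda*F$. Then $\cG_\lambda(x)$ does not depend on $\lambda$ when $|x|>\lambda$, and
\begin{equation}\label{e:GBound}
|\cG_\lambda(x)|\le C(\lambda+|x|)^{-3},\qquad |\nabla\cG_\lambda(x)|\le C(\lambda+|x|)^{-4}.
\end{equation}

\begin{lemma}\label{L:Serfati}
Let $u$ be obtained by a change of frame from a Yudovich solution with compactly supported vorticity bounded by $M$. Suppose that $u$ is normalized at scale $\rho$. Then, for all $\lambda>0$, we have $|u-\varphi_\lambda*u|\le CM\lambda$ and
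\begin{equation}\label{e:Serfati}
\varphi_\lambda*\big(u(t)-u(0)\big)(x)=-\int_0^t\!\!\int\big[\cG_\lambda(x-y)-\cG_\rho(-y)\big](u\otimes u)(s,y)\,dy\,ds .
\end{equation}
\end{lemma}

\begin{proof}
We have $u=K*\omega-U_\infty(t)$. So $u-\varphi_\lambda*u=(K-K_\lambda)*\omega$, which gives the first claim.

Since $u$ is bounded, we may test $\partial_t\omega=-\curl\dv(u\otimes u)$ against $K_\lambda(x-\cdot)$ cut off at a radius $R$, making an error of size $O(1/R)$. Letting $R\to\infty$, we get
\[
\varphi_\lambda*\big(u(t)-u(0)\big)(x)+U_\infty(t)=-\int_0^t\cG_\lambda*(u\otimes u)(s,x)\,ds .
\]
For $\lambda=\rho$ and $x=0$, the first term vanishes by the normalization. Subtracting this case from the general one gives \eqref{e:Serfati}.
\end{proof}

\begin{prop}\label{P:Apriori}
Given $M$, $N_0$, $T>0$, there are $\rho\ge1$ and $C_T$ with the following property. If $u$ is as in Lemma \ref{L:Serfati} and $|u(0,x)|\le N_0h(|x|)$, then $|u(t,x)|\le C_Th(|x|)$ on $[0,T]\times\R^2$.
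\end{prop}

\begin{proof}
Set
\[
H(x)=h\big(\max(|x|,\rho)\big),\qquad \cD=\int_\rho^\infty\frac{h(r)}{r^2}\,dr,\qquad N(t)=\sup_x\frac{|u(t,x)|}{H(x)},\qquad I(t)=\int_0^tN^2 .
\]
The function $N$ is bounded because $u$ is. Since $h$ is nondecreasing, $h(\rho)/\rho\le\cD$.

Fix $x$ and let $R=\max(|x|,\rho)$. Take $\lambda=\vartheta h(R)$, where $0<\vartheta\le1/\cD$. Then $\lambda\le R$. On $B_{4R}$ we have $H\le4h(R)$. So \eqref{e:GBound} gives
\begin{align*}
\int_{|y|\le4R}|\cG_\lambda(x-y)|H(y)^2\,dy&\le C\frac{h(R)^2}{\lambda}=C\frac{h(R)}{\vartheta},\\
\int_{|y|\le4R}|\cG_\rho(-y)|H(y)^2\,dy&\le Ch(R)\int_0^\infty\frac{h(\max(r,\rho))}{(\rho+r)^2}\,dr\le Ch(R)\cD .
\end{align*}
For $|y|>4R$, we have $\cG_\lambda(x-y)=\cG_\rho(x-y)$. By the mean value theorem and the monotonicity of $h(r)/r$,
\[
\int_{|y|>4R}\big|\cG_\lambda(x-y)-\cG_\rho(-y)\big|H(y)^2\,dy\le CR\int_R^\infty\frac{h(r)^2}{r^3}\,dr\le Ch(R)\cD .
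\]
Also, $|\varphi_\lambda*u(0)(x)|\le2N_0h(R)$. We insert these bounds in Lemma \ref{L:Serfati}, divide by $H(x)=h(R)$, and use $\cD\le1/\vartheta$. The result is
\[
N(t)\le2N_0+CM\vartheta+C\vartheta^{-1}I(t)\qquad\text{for all }0<\vartheta\le1/\cD .
\]
As long as $I(t)\le\cD^{-2}$, we may take $\vartheta=I(t)^{1/2}$, or let $\vartheta\to0$ if $I(t)=0$. We find $N\le C_1(1+I^{1/2})$, where $C_1$ depends only on $M$ and $N_0$, and not on $\rho$. Hence $I'\le2C_1^2(1+I)$, and $I(t)\le e^{2C_1^2t}$.

By \eqref{e:Dini}, we can choose $\rho$ so large that $\cD^{-2}>e^{2C_1^2T}$. By continuity of $I$, the estimate then holds on all of $[0,T]$. Since $H\le h(\rho)h(|\cdot|)$, the proof is complete.
\end{proof}

\begin{prop}\label{P:Existence}
For every $T>0$ there is a solution on $[0,T]$ with initial velocity $u_0$ that satisfies $|u(t,x)|\le C_Th(|x|)$.
\end{prop}

\begin{proof}
Write $u_0=\nabla^\perp\psi_0$ with $\psi_0(0)=0$, so that $|\psi_0(x)|\le C|x|h(|x|)$. Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and set $u_0^n=\nabla^\perp(\chi(\cdot/n)\psi_0)$. Then $|u_0^n|\le N_0h(|\cdot|)$ and $|\curl u_0^n|\le M$, with $N_0$ and $M$ independent of $n$.

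Let $\rho$ be given by Proposition \ref{P:Apriori}. Let $u^n$ be the Yudovich solution with data $u_0^n$, normalized at scale $\rho$. Then $|u^n|\le C_Th(|\cdot|)$.

By Lemma \ref{L:BS}, the $u^n$ are locally equicontinuous in $x$. They are also locally equicontinuous in $t$. Indeed, for fixed $\lambda$, \eqref{e:Serfati} shows that $\varphi_\lambda*u^n$ is Lipschitz in $t$, locally uniformly in $x$ and uniformly in $n$, while $|u^n-\varphi_\lambda*u^n|\le CM\lambda$. So a subsequence converges locally uniformly, and the vorticities converge weak-$*$. The limit is the required solution.
\end{proof}

\section{Uniqueness of sublinear solutions}\label{S:Unique}

\noindent If $u$ is a solution, then so is $u^{(j)}(t,x)=2^{-j}u(t,2^jx)$, with the same bound on the vorticity. If $|u|\le B\jx$, then $|u^{(j)}|\le B\jx$ for all $j\ge0$. We can thus apply the lemmas of Section \ref{S:Prelim} at every scale, with uniform constants.

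In this section, $W=\jx^{-5}$. For a divergence-free field $v$ and $j\ge0$, we set
\[
\|v\|_j=\|v^{(j)}\|_W,\qquad [v]_j=\|(I-\Pi)v^{(j)}\|_W,\qquad A^j[v]=A_{2^j}[v]=A_1[v^{(j)}].
\]
Then $[v]_j+|\Pi v^{(j)}|\le C\|v\|_j$. The functional $U_2-U_1$ vanishes on $\cA$, so
\[
\big|U_{2^{i+1}}[v]-U_{2^i}[v]\big|\le C2^i[v]_i .
\]
Summing over $i<j$, we obtain
\begin{equation}\label{e:Reconstruct}
\|v\|_j\le C|A^j[v]|+C2^{-j}|U_1[v]|+C\sum_{i\le j}2^{i-j}[v]_i .
\end{equation}
The functional $A_2-A_1$ also vanishes on $\cA$. We will use this with \eqref{e:Velocity} and \eqref{e:NTest} to estimate the change in the strain from one scale to the next.

Finally, let
\[
\eta_j=2^{-j}h(2^j),\qquad \zeta_j=\sum_{0\le i\le j}2^{i-j}\eta_i .
\]
The sequence $(\eta_j)$ is nonincreasing. By \eqref{e:Dini}, both sequences are summable. Since $h(2^j|x|)\le h(2^j)\jx$, we have $\|u_0\|_j\le C\eta_j$.

Our first proposition shows that an arbitrary sublinear solution inherits a Dini condition from its data.

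\begin{prop}\label{P:Upgrade}
If $u$ is a sublinear solution on $[0,T]$ with initial velocity $u_0$, then $\|u(t)\|_j\le C\zeta_j$ for all $j\ge0$ and $t\in[0,T]$.
\end{prop}

\begin{proof}
We have $|u|\le B\jx$ for some $B$. Fix $j$, and let
\[
L=\Pi u^{(j)},\qquad w=u^{(j)}-L,\qquad F=u^{(j)}\otimes u^{(j)}-L\otimes L=u^{(j)}\otimes w+w\otimes L .
\]
By both parts of Lemma \ref{L:Velocity}, $\partial_tw=-(I-\Pi)\cN F$. We apply Lemma \ref{L:Energy} with $f=w\cdot\nabla L$ and $\sigma=0$. Since $|L|\le CB$ and $\jx^{-1}|F|\le CB|w|$, we get
\[
\frac{d}{dt}\|w\|_W^2\le CB\|w\|_W^2 .
\]
Hence
\begin{equation}\label{e:Beta}
[u(t)]_j\le C\eta_j .
\end{equation}

Next, we apply $A_2-A_1$ to \eqref{e:Velocity} for $u^{(j)}$. By Lemma \ref{L:Velocity} we may again replace $u^{(j)}\otimes u^{(j)}$ by $F$. Then \eqref{e:NTest} gives
\[
\Big|\frac{d}{dt}\big(A^{j+1}[u]-A^j[u]\big)\Big|\le C\int W|F|\le C\|u\|_j[u]_j .
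\]
Because $u$ is sublinear, $A^k[u(t)]\to0$ as $k\to\infty$. Summing over scales, we find
\[
|A^j[u(t)]|\le C\eta_j+C\int_0^t\sum_{k\ge j}\eta_k\|u\|_k\,ds .
\]
Let $a_j(t)=\sup_{k\ge j}|A^k[u(t)]|$, which is bounded. By \eqref{e:Reconstruct} and \eqref{e:Beta},
\begin{equation}\label{e:Uk}
\|u\|_k\le C(\zeta_k+a_j)\quad\text{for }k\ge j .
\end{equation}
Since $(\eta_k)$ is nonincreasing and both $(\eta_k)$ and $(\zeta_k)$ are summable, it follows that
\[
a_j(t)\le C\eta_j+C\int_0^ta_j\,ds .
\]
Gronwall's inequality gives $a_j\le C\eta_j$. The claim now follows from \eqref{e:Uk}.
\end{proof}

\begin{prop}\label{P:Unique}
Two sublinear solutions with initial velocity $u_0$ that are normalized at scale $1$ are equal.
\end{prop}

\begin{proof}
Let $u$, $\ou$ be the solutions, and set $v=u-\ou$ and $d(t)=\sup_{j\ge0}\|v(t)\|_j$. The function $d$ is bounded and measurable, and $U_1[v]=0$.

Fix $j$, and let
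\[
L=\Pi v^{(j)},\qquad w=v^{(j)}-L,\qquad F=u^{(j)}\otimes v^{(j)}+v^{(j)}\otimes\ou^{(j)} .
\]
We apply Lemma \ref{L:Energy} with $\sigma=0$ and
\[
f=u^{(j)}\cdot\nabla L+v^{(j)}\cdot\nabla\ou^{(j)} .
\]
All of the velocities involved are bounded by $C\jx$, uniformly in $j$. In particular, the strains $A_R[\ou^{(j)}]$, $R\ge1$, are uniformly bounded. By \eqref{e:GradSplit},
\[
|f|\le C\jx|L|+\big(C+g[\ou^{(j)}]\big)|v^{(j)}|,\qquad \jx^{-1}|F|\le C|v^{(j)}| .
\]
We have $|L|+\|w\|_W\le Cd$. Applying Lemma \ref{L:Yudovich} to $w$ and to $v^{(j)}$, we obtain $\frac{d}{dt}\|w\|_W^2\le C\mu(d^2)$. That is,
\begin{equation}\label{e:Diff1}
[v(t)]_j^2\le C\int_0^t\mu(d^2)\,ds .
\end{equation}

For the strain, \eqref{e:Velocity}, \eqref{e:NTest}, and Proposition \ref{P:Upgrade} give
\[
\Big|\frac{d}{dt}\big(A^{j+1}[v]-A^j[v]\big)\Big|\le C\int W|F|\le C\big(\|u\|_j+\|\ou\|_j\big)\|v\|_j\le C\zeta_j\,d .
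\]
Since $v(0)=0$, $A^k[v(t)]\to0$, and $(\zeta_k)$ is summable,
\begin{equation}\label{e:Diff2}
|A^j[v(t)]|\le C\int_0^td\,ds .
\end{equation}
Inserting \eqref{e:Diff1} and \eqref{e:Diff2} in \eqref{e:Reconstruct}, we conclude that $d(t)^2\le C\int_0^t\mu(d^2)\,ds$. By Osgood's lemma, $d\equiv0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:Main}}]
For (i), we normalize the solutions of Proposition \ref{P:Existence} at scale $1$, using \eqref{e:Normalize}. By Proposition \ref{P:Unique}, the solutions for different $T$ agree, and so they define a solution $u$ on $[0,\infty)$. Any other sublinear solution becomes $u$ once it is normalized, and the inverse of a change of frame is a change of frame.

Part (ii) follows from Propositions \ref{P:Screening} and \ref{P:Inequivalent}, together with the smoothness statement in Theorem \ref{T:Gauge}.
\end{proof}

\section{Growth in time of bounded solutions}\label{S:Time}

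\noindent We identify $\R^2$ with $\mathbb C$.

\begin{lemma}\label{L:Epicycles}
For each $n\ge1$ there is a smooth solution $u_n$ of \eqref{e:Euler} on $[0,\infty)$, supported in the closed disk of radius $5^n$, such that
\[
\|u_n(t)\|_{L^\infty}\le C\log(2+t),\qquad \|\nabla^mu_n(t)\|_{L^\infty}\le C_m\quad(m\ge1),\qquad \|u_n(\pi5^n)\|_{L^\infty}\ge\frac n5 .
\]
The constants do not depend on $n$.
\end{lemma}

\begin{proof}
For $1\le k\le n$, let $c_k=1$ if $k$ is odd and $c_k=2$ if $k$ is even. Let $\Theta_k=c_k5^{-k}$, and let $\Theta_{n+1}=0$. Define
\[
z_n=0,\qquad z_{k-1}(t)=z_k(t)+(-1)^k5^{k-1}c_k^{-1}e^{i\Theta_kt}.
\]
Let $Q_k$ be the disk of radius $5^k$ about $z_k$, with $Q_0=\emptyset$. Then $Q_{k-1}$ and $z_{k-1}$ lie in the concentric disk $\frac12Q_k$ of half the radius. Take a smooth function $\chi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and set
\[
u_n(t,z)=\sum_{k=1}^ni(\Theta_k-\Theta_{k+1})\,\chi\big(5^{-k}|z-z_k|\big)\,(z-z_k).
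\]
By downward induction on $k$, the terms of index at least $k$ add up on $\frac12Q_k$ to
\[
z_k'+i\Theta_k(z-z_k)=z_{k-1}'+i\Theta_k(z-z_{k-1}).
\]
Consequently, on $Q_k\setminus Q_{k-1}$,
\begin{equation}\label{e:Annulus}
u_n=z_k'+i\Big[\Theta_{k+1}+(\Theta_k-\Theta_{k+1})\chi\big(5^{-k}|z-z_k|\big)\Big](z-z_k).
\end{equation}
There, the vorticity is a fixed function of $|z-z_k(t)|$, and $u_n-z_k'$ is tangent to the circles about $z_k$. So the smooth divergence-free field $u_n$ solves \eqref{e:Euler}. The bounds on the derivatives follow from \eqref{e:Annulus}.

Next,
\[
z_k'(t)=\frac i5\sum_{k<l\le n}(-1)^le^{i\Theta_lt}.
\]
At $t=0$ the sum alternates. Hence $|z_k'(t)|\le\frac15+\sum_l\min(1,5^{-l}t)\le C\log(2+t)$, and \eqref{e:Annulus} gives the bound on $u_n$.

At $t=\pi5^n$ we have $e^{i\Theta_lt}=(-1)^l$ for every $l\le n$. Since $u_n(t,z_0)=z_0'(t)$, the velocity at $z_0$ then has modulus $n/5$.
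\end{proof}

We use two classical facts about the Navier--Stokes equations. First, each divergence-free $u_0\in W^{1,\infty}(\R^2)$ generates a unique global mild solution, whose $L^\infty$ norm on $[0,T]$ is bounded in terms of $T$ and $\|u_0\|_{W^{1,\infty}}$ \cite{GMS}; see also \cite{Zelik,Gallay}. Second, for smooth compactly supported data, the solutions with viscosity $\nu$ converge as $\nu\to0$ to the solution of \eqref{e:Euler}, uniformly on $[0,T]\times\R^2$ for every $T$ \cite[Chapter 3]{MB}.

\begin{proof}[\textbf{Proof of Theorem \ref{T:Time}}]
For (i), we add translates of the solutions $u_n$ having disjoint supports. At time $\pi5^n$, the sum vanishes at some points and has modulus at least $n/5$ at others.

For (ii), let $\|v\|_{W^{1,\infty}}=\max(\|v\|_{L^\infty},\|\nabla v\|_{L^\infty})$, and choose $C_0\ge\sup_n\|u_n(0)\|_{W^{1,\infty}}$. Let $\cX_0$ be the set of smooth, compactly supported, divergence-free fields with $\|v\|_{W^{1,\infty}}\le C_0$. Let $\cX$ be its closure under locally uniform convergence. Then $\cX$ is a compact metric space, and its topology is induced by the norm $\|\jx^{-1/2}v\|_{L^\infty}$.

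The mild solution at time $t$ depends continuously on $u_0\in\cX$ in this norm. Indeed, the kernel of $e^{t\Delta}\mathbb P\dv$ is bounded by $C(\sqrt t+|x|)^{-3}$. So the difference $v$ of two solutions satisfies, for $t\le T$,
\[
\|\jx^{-1/2}v(t)\|_{L^\infty}\le C_T\|\jx^{-1/2}v(0)\|_{L^\infty}+C_T\int_0^t(t-s)^{-1/2}\|\jx^{-1/2}v(s)\|_{L^\infty}\,ds,
\]
and Gronwall's inequality applies. It follows that, for each $m\ge1$, the set
\[
\mathcal O_m=\Big\{u_0\in\cX:\ \sup_{t\ge0}\|u(t)\|_{L^\infty}>m\Big\}
\]
is open.

We claim that $\mathcal O_m$ is dense. Fix $n>5m$, and let $w^\lambda$ be the solution with viscosity $1/\lambda$ and data $u_n(0)$. For large $\lambda\ge1$, we have $\|w^\lambda(\pi5^n)\|_{L^\infty}>m$. Now $w^\lambda(t/\lambda,x/\lambda)$ solves the equations with unit viscosity. So $w_0=u_n(0,\cdot/\lambda)$ belongs to $\cX_0\cap\mathcal O_m$.

Given $v_0\in\cX_0$, consider $v_0+w_0(\cdot-\xi)$, which lies in $\cX_0$ for large $|\xi|$. As $|\xi|\to\infty$, it converges to $v_0$ in $\cX$, while its translate $v_0(\cdot+\xi)+w_0$ converges to $w_0$. Since $\mathcal O_m$ is open and invariant under translations, $v_0+w_0(\cdot-\xi)\in\mathcal O_m$ for large $|\xi|$. This proves the claim.

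By Baire's theorem, $\bigcap_m\mathcal O_m$ is dense in $\cX$. The solutions with data in this set are bounded on finite time intervals but not on $[0,\infty)$.
\end{proof}

\begin{remark}
The proof shows that the conclusion of Theorem \ref{T:Time}(ii) holds for generic data in $\cX$. For the Euler equations, the optimal growth rate lies between the logarithmic lower bound above and the linear upper bound of \cite{Zelik,Gallay}. We have not determined it.
\end{remark}

\end{document}
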